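\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem*{thmMain}{Theorem \ref{thm:main}}
\newtheorem*{thmSpecial}{Theorem \ref{thm:special}}
\newtheorem{conj}{Conjecture}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[prop]{Remark}
\newtheorem{example}[prop]{Example}
\numberwithin{prop}{section}
\numberwithin{equation}{section}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
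\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\covol}{\operatorname{covol}}

\title[Lehmer's problem and the dimension of an orbit]{Lehmer's problem and the dimension of a Galois orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the Weil height of an algebraic number from below in terms of the rank $r$ of the group generated by its conjugates, with no reference to its degree, which can be as large as $2^r r!$. If the number is not a root of unity and no two of its conjugates differ by one, its height is at least $\exp(-(\log r)^{3/2+o(1)})$. Earlier methods give a bound that is exponentially small in a power of $r$. For symmetric and alternating Galois groups we obtain $r^{-1-o(1)}$, where the exponent is best possible, and for solvable groups we obtain a power of $r$. The main tool is a theorem on lattices: under any finite group of symmetries, some vector within a polynomial factor of the minimum has an orbit of quasi-polynomial size.
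\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $K$ be a number field. For a place $v$ of $K$, write $|\cdot|_v$ for the absolute value at $v$ that restricts to a standard absolute value on $\bQ$, and put $d_v=[K_v:\bQ_v]/[K:\bQ]$. The \emph{Weil height} of $\al\in K^\times$ is
\[
 h(\al)=\sum_v d_v\log\max\{1,|\al|_v\}.
\]
It is independent of $K$, and it is zero exactly when $\al$ is a root of unity. \emph{Lehmer's problem} \cite{Lehmer} asks whether all other algebraic numbers of degree $d$ satisfy $h(\al)\geq c/d$ for an absolute constant $c>0$. The strongest general estimate is still that of Dobrowolski \cite{Dob},
\[
 h(\al)\gg \frac1d\left(\frac{\log\log d}{\log d}\right)^3 .
\]
Amoroso and David \cite{ADa} found a version of this estimate for several numbers. We shall use the explicit form due to Amoroso and Viada \cite[Corollary 1.6]{AVi}: if $\al_1,\ldots,\al_k$ are multiplicatively independent elements of a number field of degree $D$, then
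\begin{equation}\label{eqn:AV}
 h(\al_1)\cdots h(\al_k)\geq D^{-1}\big(1050\,k^5\log 3D\big)^{-k^2(k+1)^2}.
\end{equation}

Allcock and Vaaler \cite{AV} realized the height as an $L^1$ norm on the $\bQ$-vector space $\cF=\Qbar^\times/\Tor(\Qbar^\times)$. The degree fits poorly with this linear structure, since degrees tend to multiply when vectors are added. Fili and Miner \cite{FM} therefore proposed to replace it by linear data. Along the way they formulated $L^p$ versions of Lehmer's conjecture, of which the case $p=\infty$ has since been proved by Dimitrov \cite{Dim}. Our aim is to prove unconditional lower bounds in which the degree is replaced by the simplest linear invariant of a Galois orbit, its dimension.

We follow the notation of \cite{AV, FM}. The class of $\al$ in $\cF$ is $f_\al$, and $\|f_\al\|_1=2h(\al)$. The \emph{minimal field} $K_f$ of $f\in\cF$ is the fixed field of the stabilizer of $f$ in $\Gal(\Qbar/\bQ)$, so that $\delta(f)=[K_f:\bQ]$ is the size of the orbit of $f$. One calls $f$ \emph{Lehmer irreducible}, and writes $f\in\cL$, if $f=f_\al$ for some $\al\in K_f$. Equivalently, $f$ has a representative such that no quotient of two distinct conjugates is a root of unity. Every $f$ has a positive integer multiple in $\cL$, and Lehmer's conjecture amounts to the statement that $\delta(f)\|f\|_1\gg1$ for $0\neq f\in\cL$ \cite[\S3]{FM}. We define
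\[
 r(f)=\dim_{\bQ}\operatorname{span}_{\bQ}\{\sigma f:\sigma\in\Gal(\Qbar/\bQ)\}.
\]
Thus $r(f_\al)$ is the rank of the group generated by the conjugates of $\al$. We write $G_f$ for the Galois group of the normal closure of $K_f$. It acts faithfully on the above span.

The rank is subadditive, $r(f+g)\leq r(f)+r(g)$, and it can be far smaller than the degree. By the work of Berry, Dubickas, Elkies, Poonen and Smyth \cite{BDEPS}, which rests on a theorem of Feit, the exact range for $r=r(f)>10$ is
\[
 r\leq\delta(f)\leq |G_f|\leq 2^r r!.
\]
Height bounds depending on $r$ appear in the study of generators of Galois extensions by Amoroso and Masser \cite{AM}, and in the explicit version of Jenvrin \cite{J1} (see also \cite{Rov}). They are obtained by estimating the order of a finite subgroup of $\GL_r(\bZ)$, and so they lose a factor of about $r^r$. Inserting $|G_f|\leq 2^rr!$ into \eqref{eqn:AV} with $k$ near $r^{1/4}$ gives the better bound $\|f\|_1\geq\exp(-r^{3/4+o(1)})$ for $0\ne f\in\cL$. We know of no stronger one in the literature.

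We avoid the order of the group by moving to another vector of the Galois module, one which is not much longer but has far fewer conjugates. Our first result says that such a vector always exists.

\begin{thm}\label{thm:lattice}
There is an absolute constant $c$ with the following property. Let a finite group $G$ act on a lattice $X$ of rank $r$, preserving a norm $\|\cdot\|$ on $X\otimes\bR$, and let $0\neq x\in X$. Then there are a vector $0\neq u\in X$ with
\[
 \|u\|\leq r^{5/2}\|x\|
\]
and a chain of subgroups $G=H_0\geq H_1\geq\cdots\geq H_s$ such that $H_s$ fixes $u$, $s\leq 1+\log_2r$, and $[H_i:H_{i+1}]\leq(2r)^c$ for every $i$. If $G$ is solvable, one can arrange that $[G:H_s]\leq(2r)^c$.
\end{thm}

\noindent In particular the orbit of $u$ has at most $(2r)^{c(1+\log_2r)}$ elements. The proof uses the classification of finite simple groups. From Theorem \ref{thm:lattice} we deduce our main result.

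\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every $0\neq f\in\cL$ with $r(f)=r$ satisfies
\[
 \|f\|_1\geq\Phi(r):=\exp\big(-C(\log 16r)^{3/2}(\log\log 16r)^{1/4}\big).
\]
\end{thm}

\noindent For example, a Lehmer irreducible product of powers of roots of a polynomial of degree $n$ has norm at least $\Phi(n)$ unless it is a root of unity, although its degree may be $n!$. For two large families of Galois groups we can do better.

\begin{thm}\label{thm:special}
Let $0\neq f\in\cL$ and $r=r(f)$.
\begin{enumerate}
 \item If $G_f$ is a symmetric or alternating group, then $\|f\|_1\geq c_\ep\,r^{-1-\ep}$ for every $\ep>0$, where $c_\ep>0$ depends only on $\ep$.
 \item If $G_f$ is solvable, then $\|f\|_1\geq(2r)^{-C}$ with $C$ absolute.
\end{enumerate}
\end{thm}

\noindent The exponent $1$ in the first part cannot be lowered (Example \ref{ex:sharp}). Amoroso \cite{Am} and Jenvrin \cite{J2} have precise results on Galois generators lying in the natural permutation module of a symmetric or alternating group, whereas Theorem \ref{thm:special} covers every representation. Alternating groups and independent conjugates are also used together in the recent preprint \cite{BRD}, on fields of bounded root discriminant. Our results suggest the following linear form of Lehmer's conjecture.

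\begin{conj}\label{conj:rank}
There is an absolute constant $c>0$ such that $r(f)\,\|f\|_1\geq c$ for all $0\neq f\in\cL$.
\end{conj}

\noindent This would imply Lehmer's conjecture. We prove neither Lehmer's conjecture nor the $L^p$ conjectures of \cite{FM}, and when $r(f)$ is comparable to $\delta(f)$ our bounds are weaker than Dobrowolski's. What we prove is Conjecture \ref{conj:rank} with $r$ replaced by a quasi-polynomial function of $r$.

Section \ref{sect:lattice} is about lattices and finite groups only, and it ends with the proof of Theorem \ref{thm:lattice}. In Section \ref{sect:torsion} we use Lehmer irreducibility to remove the roots of unity from the group generated by the conjugates. Section \ref{sect:bounds} contains the proofs of Theorems \ref{thm:main} and \ref{thm:special}, followed by examples. All implied constants are absolute.

\section{Short vectors with small orbits}\label{sect:lattice}

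\subsection{Heights of vectors}\label{sect:heights}
Let $G$, $X$ and $\|\cdot\|$ be as in Theorem \ref{thm:lattice}. The ellipsoid of largest volume inside the unit ball is unique, hence $G$-invariant. By John's theorem it defines a $G$-invariant Euclidean norm $|\cdot|$ with
\begin{equation}\label{eqn:john}
 \|y\|\leq|y|\leq\sqrt r\,\|y\|\quad\text{for all}\quad y\in X\otimes\bR.
\end{equation}

We shall split vectors into eigenvectors many times in succession. To avoid returning to $X$ after each step, we work over the field $F\subset\bC$ generated by the $|G|$-th roots of unity. Put $V=X\otimes F$. If $v$ is a finite place of $F$, let $\|w\|_v$ be the largest $v$-adic absolute value of a coordinate of $w\in V$ in a basis of $X$. If $v$ is infinite, let $\|w\|_v$ be the Hermitian length of the image of $w$ in $X\otimes\bC$. All of these norms are $G$-invariant. For $w\neq0$ set
\[
 \cH(w)=\prod_v\|w\|_v^{d_v}.
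\]
This height is invariant under $G$ and under $\Gal(F/\bQ)$, and $\cH(x)\leq|x|$ for $0\neq x\in X$. The following standard lemma leads back to the lattice.

\begin{lemma}\label{lemma:descent}
Let $0\neq w\in V$. The $F$-span of the conjugates of $w$ under $\Gal(F/\bQ)$ contains a vector $0\neq u\in X$ with $|u|\leq\sqrt r\,\cH(w)$.
\end{lemma}
\begin{proof}
The span is Galois stable, so it equals $U\otimes F$ for a subspace $U\subseteq X\otimes\bQ$, of dimension $e$ say. Choose conjugates $w_1,\ldots,w_e$ of $w$ which form a basis of it, and let $\Delta\in F^\times$ be the determinant of their coordinates in a basis of $U\cap X$. The latter basis extends to a basis of $X$, so $|\Delta|_v\leq\prod_i\|w_i\|_v$ at the finite places. At the infinite places, Hadamard's inequality gives $|\Delta|_v\covol(U\cap X)\leq\prod_i\|w_i\|_v$. By the product formula, $\covol(U\cap X)\leq\cH(w)^e$. Minkowski's theorem now provides a nonzero vector of length at most $\sqrt e\,\cH(w)$.
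\end{proof}

The projector onto an eigenspace of an abelian group $A$ has denominator $|A|$, which may be exponential in $r$. The next lemma shows that for at least one eigenspace the true cost is paid for by the drop in dimension. The argument at the finite places is modelled on the classical bound for the conductor of a singular curve \cite[Chapter IV]{Serre}.

\begin{lemma}\label{lemma:eigen}
Let $W\subseteq V$ be a subspace, and let $A\leq G$ preserve $W$ and act on it through an abelian group. Let $W=\bigoplus_\chi W_\chi$ be the decomposition by characters of $A$, and let $0\neq w=\sum_\chi w_\chi\in W$. Then there is a character $\chi$ with $w_\chi\neq0$ and
\[
 \cH(w_\chi)^2\dim W_\chi\leq\cH(w)^2\dim W.
\]
\end{lemma}
\begin{proof}
Let $w_1,\ldots,w_n$ be the nonzero components of $w$, with characters $\chi_1,\ldots,\chi_n$. Distinct characters are linearly independent, so there are $a_1,\ldots,a_n\in A$ with $\Delta=\det(\chi_i(a_j))\neq0$.

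Let $v$ be finite. The residue field of $\overline{F_v}$ is infinite. Hence there is a linear form $\lambda$ on $X\otimes\overline{F_v}$, with integral coefficients, such that $|\lambda(w_i)|_v=\|w_i\|_v$ for all $i$: scale each $w_i$ to have norm one, and lift a form which vanishes at none of the reductions. The $n\times n$ matrix with entries
\[
 \lambda(a_ja_lw)=\sum_{i=1}^n\lambda(w_i)\chi_i(a_j)\chi_i(a_l)
\]
has determinant $\Delta^2\prod_i\lambda(w_i)$, and its entries have absolute value at most $\|w\|_v$. Therefore
\[
 |\Delta|_v^2\prod_i\|w_i\|_v\leq\|w\|_v^n.
\]

Let $v$ be infinite. Then $|\Delta|_v^2\leq n^n$ by Hadamard's inequality. The $w_i$ are orthogonal because $A$ acts unitarily, so $\prod_i\|w_i\|_v^2\leq(\|w\|_v^2/n)^n$. Therefore
\[
 |\Delta|_v^2\prod_i\|w_i\|_v\leq n^{n/2}\|w\|_v^n.
\]

The product formula gives $\prod_i\cH(w_i)^2\leq n^n\cH(w)^{2n}$. We also have $\prod_i\dim W_{\chi_i}\leq(\dim W/n)^n$. So the geometric mean of the numbers $\cH(w_i)^2\dim W_{\chi_i}$ is at most $\cH(w)^2\dim W$, and one of them is no larger than this mean.
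\end{proof}

\subsection{Abelian subgroups with few conjugates}
We next find the groups $A$ to which Lemma \ref{lemma:eigen} will be applied. The case division is the usual one in work on Jordan's theorem, such as \cite{Collins}.

\begin{lemma}\label{lemma:simple}
Let $S\leq\operatorname{PGL}_n(\bC)$ be a finite nonabelian simple group. Then $S$ has a nontrivial element with at most $n^{O(1)}$ images under $\operatorname{Aut}(S)$.
\end{lemma}
\begin{proof}
We use the classification. The facts quoted below can be found in \cite[Chapter 5]{KL}. Since $n\geq2$, we may ignore finitely many groups. If $S$ is alternating of degree $m\geq9$, then $n\geq m-2$, and the $3$-cycles form an invariant set of fewer than $m^3$ elements.

Let $S$ be of Lie type over $\bF_q$, of untwisted rank $m$. By the theorem of Landazuri and Seitz \cite{LS}, $q^m\leq n^{O(1)}$. If $m\leq8$, then $|S|\leq q^{O(1)}$ and any nontrivial element will do. If $m>8$, then $S$ is classical, and its natural module has dimension $e\leq2m+1$ over a field with at most $q^2$ elements. A long root element is represented by a matrix $g$ with $g-1$ of rank at most two. There are at most $q^{8e}$ such matrices, which bounds the size of its conjugacy class in $S$. Finally $|\operatorname{Out}(S)|\leq q^{O(m)}$.
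\end{proof}

\begin{lemma}\label{lemma:abelian}
There is an absolute constant $c_1$ with the following property. Let $H\leq\GL_n(\bC)$ be finite, and let $N$ be a normal subgroup of $H$ containing a nonscalar matrix. Then $N$ has an abelian subgroup which contains a nonscalar matrix and has at most $n^{c_1}$ conjugates in $H$.
\end{lemma}
\begin{proof}
Let $Z$ be the group of scalars in $N$, and let $M/Z$ be a minimal normal subgroup of $H/Z$ contained in $N/Z$. If $M$ is abelian we take $M$ itself. Otherwise the center of $M$ is $Z$, by minimality. It then suffices to find $g\in M\setminus Z$ such that the coset $gZ$ has $n^{O(1)}$ conjugates in $H/Z$, since we may take $\langle g,Z\rangle$.

Suppose that $M/Z$ is abelian. Each $g\in M\setminus Z$ is conjugate to $zg$ for some scalar $z\neq1$, and so has trace zero. Hence representatives $g_i$ of the cosets of $Z$ satisfy $\operatorname{tr}(g_ig_j^{-1})=0$ for $i\neq j$. They are therefore linearly independent, and $|M/Z|\leq n^2$. Any $g$ will do.

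Otherwise $M/Z=S_1\times\cdots\times S_l$, where the $S_i$ are nonabelian simple groups permuted by $H$. Let $M_i$ be the preimage of $S_i$. For $g\in M_j$ and $i\neq j$, taking commutators with $g$ defines a homomorphism $S_i\to Z$, which must be trivial. So the $M_i$ commute with one another. Choose $g_i\in M_i\setminus Z$ for each $i$. None of these matrices is a linear combination of the others, since $g_i$ would then be central in $M_i$. Thus $l\leq n^2$. The element of $S_1$ given by Lemma \ref{lemma:simple} has $n^{O(1)}$ conjugates in each $S_i$, and hence $n^{O(1)}$ conjugates in all.
\end{proof}

\subsection{The chain of subgroups and proof of Theorem \ref{thm:lattice}}

\begin{proof}[Proof of Theorem \ref{thm:lattice}]
We construct subgroups $H_i$ and vectors $0\neq w_i\in V$, starting from $H_0=G$ and $w_0=x$. Let $W_i$ be the $F$-span of $H_iw_i$, and let $n_i=\dim W_i$. We shall maintain the inequalities
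\begin{equation}\label{eqn:invariant}
 n_i\leq2^{-i}r\quad\text{and}\quad\cH(w_i)^2\,n_i\leq4^i\,r\,|x|^2,
\end{equation}
which hold for $i=0$.

Suppose that $n_i\geq2$. Then the image $\overline H$ of $H_i$ in $\GL(W_i)$ does not consist of scalars. By Lemma \ref{lemma:abelian} it has a nonscalar abelian subgroup $\overline A$ with at most $n_i^{c_1}$ conjugates. Let $A$ be the preimage of $\overline A$ in $H_i$, let $W_i=\bigoplus W_\chi$ be the decomposition under $A$, and let $\chi_0$ be a character whose eigenspace has the largest dimension. Take $a\in A$ which is not scalar on $W_i$. Since $H_iw_i$ spans $W_i$, there is $g\in H_i$ with
\[
 w=(a-\chi_0(a))\,gw_i\neq0.
\]
This vector has no $\chi_0$-component, and $\cH(w)\leq2\cH(w_i)$. Lemma \ref{lemma:eigen} gives $\chi\neq\chi_0$ with $w_\chi\neq0$ and
\[
 \cH(w_\chi)^2\dim W_\chi\leq4\,\cH(w_i)^2\,n_i .
\]
Put $w_{i+1}=w_\chi$, and let $H_{i+1}$ be the stabilizer of $W_\chi$ in $H_i$. Then $W_{i+1}\subseteq W_\chi$, and $\dim W_\chi\leq n_i/2$ by the choice of $\chi_0$. So \eqref{eqn:invariant} holds for $i+1$. Each translate of $W_\chi$ under $H_i$ is an eigenspace of a conjugate of $\overline A$, so $[H_i:H_{i+1}]\leq r^{c_1+1}$.

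After $j\leq\log_2r$ steps we reach $n_j=1$, and then $\cH(w_j)\leq r^{3/2}|x|$. The group $H_j$ acts on $w_j$ by a character $\psi$, of order $q$ say. A primitive $q$-th root of unity is then an eigenvalue of an $r\times r$ integer matrix, so $\varphi(q)\leq r$ and $q\leq2r^2$. Put $s=j+1$ and $H_s=\ker\psi$. This group fixes $w_j$ and all its Galois conjugates. It therefore fixes the vector $u$ which Lemma \ref{lemma:descent} attaches to $w_j$. We have $|u|\leq r^2|x|$, and \eqref{eqn:john} gives $\|u\|\leq r^{5/2}\|x\|$.

Now let $G$ be solvable. We choose $\overline A$ normal in $\overline H$ for as long as this is possible, say for all $i<i_0$. At such a step the translates of $W_\chi$ are eigenspaces of $\overline A$ itself, so $[H_i:H_{i+1}]\leq n_i/n_{i+1}$. Hence $[G:H_{i_0}]\leq r$. If $i_0=j$ we are done.

If $i_0<j$, then every abelian normal subgroup of the image $\overline H$ of $H_{i_0}$ lies in its group $Z$ of scalars. Let $E$ be the Fitting subgroup of $\overline H$. For a solvable group of this kind, $E/Z$ is abelian and is a faithful completely reducible $\overline H/E$-module \cite[Corollary 1.10]{MW}. The theorem of P\'alfy and Wolf \cite[Theorem 3.5]{MW} then gives $|\overline H/E|\leq|E/Z|^{9/4}$. The center of $E$ is $Z$, so the trace argument in Lemma \ref{lemma:abelian} gives $|E/Z|\leq r^2$. Thus $|\overline H/Z|\leq r^{13/2}$. The preimage of $Z$ stabilizes every subspace of $W_{i_0}$, so it lies in $H_j$. We conclude that $[G:H_s]\leq r\cdot r^{13/2}\cdot2r^2$.
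\end{proof}

\section{Reducing to torsion-free modules}\label{sect:torsion}

Let $L$ be a number field and let $\Lambda\subset L^\times$ be a finitely generated group. The logarithmic map embeds $X=\Lambda/\Tor(\Lambda)$ as a discrete subgroup of a finite dimensional real vector space, on which $h$ is a weighted $\ell^1$ norm. So $h$ extends to a norm on $X\otimes\bR$, invariant under every automorphism of $L$ that preserves $\Lambda$.

Theorem \ref{thm:lattice} can therefore be applied to $X$. However, a vector with a small orbit in $X$ need not have a representative of small degree, as $2^{1/N}$ shows. This difficulty remains when we start from $f\in\cL$, because $\cL$ is not closed under addition. We deal with it by making one Galois automorphism central and then arguing as in Sah's lemma.

\begin{prop}\label{prop:torsion}
Let $0\neq f=f_\al\in\cL$ with $\al\in K_f$. Let $r=r(f)$, let $L$ be the normal closure of $K_f$, and suppose that $G=G_f$ is not abelian. Then there are a subgroup $H\leq G$ of index at most $r^{c_1+1}$, an $H$-stable free abelian group $\Gamma\subset L^\times$ of rank at most $r$, and an element $1\neq\gamma\in\Gamma$ such that
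\[
 h(\gamma)\leq8r^{3/2}h(\al).
\]
\end{prop}
\begin{proof}
Let $\mu$ be the group of roots of unity of $L$. Let $\Lambda$ be generated by $\mu$ and the conjugates of $\al$. We write $\Lambda$ additively. The lattice $X=\Lambda/\mu$ has rank $r$, it is spanned by the orbit of the class $x$ of $\al$, and $G$ acts on it faithfully. We use the notation of \S\ref{sect:heights} with $\|\cdot\|=h$.

The commutator subgroup $N$ of $G$ is nontrivial, and it acts trivially on $\mu$. It has a nontrivial abelian subgroup $A$ with at most $r^{c_1}$ conjugates in $G$: take $A=N$ if $N$ consists of scalars, and use Lemma \ref{lemma:abelian} otherwise. Choose $a\in A$ and $g\in G$ with $w=(a-1)gx\neq0$. The component of $w$ at the trivial character of $A$ is zero. Hence Lemma \ref{lemma:eigen}, with $W=V$, gives a character $\chi\neq1$ of $A$ with $w_\chi\neq0$ and $\cH(w_\chi)\leq2\sqrt r\,|x|$.

Let $X_1$ be the intersection of $X$ with the sum of the eigenspaces of the Galois conjugates of $\chi$, and let $\Lambda_1$ be its preimage in $\Lambda$. By Lemma \ref{lemma:descent} and \eqref{eqn:john} there is $y\in\Lambda_1\setminus\mu$ with $h(y)\leq2r^{3/2}h(\al)$. Let $H$ be the stabilizer of $\chi$ in the normalizer of $A$. Every conjugate of $\chi$ under the normalizer occurs in $V$, so $[G:H]\leq r^{c_1+1}$. The group $H$ preserves $X_1$.

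Fix $z\in A$ with $\chi(z)\neq1$, and set
\[
 \Gamma=(z-1)^2\Lambda_1,\qquad\gamma=(z-1)^2y.
\]
The map $z-1$ is injective on $X_1$ and zero on $\mu$. It follows that $\Gamma$ is torsion-free and that $\gamma$ is nontrivial. Also $h(\gamma)\leq4h(y)$.

It remains to show that $\Gamma$ is $H$-stable. The group $B=\ker\chi$ acts trivially on $X_1$, and it contains the commutator of $z$ with any element of $H$. So $(z-1)X_1$ is $H$-stable, and therefore so is its preimage $\Lambda_2=(z-1)\Lambda_1+\mu$. For $b\in B$ we have $(b-1)\Lambda_1\subseteq\mu$. As $A$ is abelian,
\[
 (b-1)(z-1)\Lambda_1=(z-1)(b-1)\Lambda_1=0.
\]
Thus $B$ acts trivially on $\Lambda_2$, and $z$ commutes with $H$ on $\Lambda_2$. Hence $\Gamma=(z-1)\Lambda_2$ is $H$-stable.
\end{proof}

\section{Lower bounds for the height}\label{sect:bounds}

\subsection{Independent conjugates and proof of Theorem \ref{thm:main}}
The results so far, together with Dobrowolski's theorem, already give a bound of the form $(2r)^{-O(\log 2r)}$. To go further we use the whole chain of subgroups in Theorem \ref{thm:lattice}. It lets us fix several independent conjugates of $u$ at little more than the cost of fixing one.

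\begin{lemma}\label{lemma:independent}
Let a finite group $H_0$ act on a lattice $X$. Let $H_0\geq\cdots\geq H_s$ be a chain with successive indices at most $Q$, and let $0\neq u\in X$ be fixed by $H_s$. For each integer $k\geq1$, one of the following holds:
\begin{enumerate}
 \item the orbit $H_0u$ has at most $3^{k^2}$ elements;
 \item the orbit $H_0u$ contains $k$ linearly independent vectors whose common stabilizer has index at most $3^{4k^2}Q^{s+k}$ in $H_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
A finite subgroup of $\GL_m(\bZ)$ injects into $\GL_m(\bF_3)$, so its order is at most $3^{m^2}$. Let $U_i$ be the $\bQ$-span of $H_iu$. If $\dim U_0\leq k$, we are in the first case.

Otherwise, since $\dim U_s=1$, there is $i$ with $\dim U_i>k\geq\dim U_{i+1}$. The space $U_i$ is the sum of the spaces $gU_{i+1}$ with $g\in H_i$. Add these one at a time, each time increasing the dimension, until the dimension is at least $k$. This gives
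\[
 U=g_1U_{i+1}+\cdots+g_mU_{i+1},\qquad m\leq k\leq\dim U\leq2k.
\]
The group $\bigcap_lg_lH_{i+1}g_l^{-1}$ has index at most $Q^k$ in $H_i$, and it preserves the lattice $U\cap X$. A subgroup of it of index at most $3^{4k^2}$ therefore fixes $U$ pointwise. Since $U$ is spanned by elements of $H_0u$, we are in the second case.
\end{proof}

We can now prove the main result, which reads as follows.

\begin{thmMain}
There is an absolute constant $C$ such that every $0\neq f\in\cL$ with $r(f)=r$ satisfies
\[
 \|f\|_1\geq\exp\big(-C(\log 16r)^{3/2}(\log\log 16r)^{1/4}\big).
\]
\end{thmMain}
\begin{proof}
Write $f=f_\al$ with $\al\in K_f$. If $G_f$ is abelian, then $h(\al)\geq(\log5)/12$ by the theorem of Amoroso and Dvornicich \cite{ADv}. Otherwise let $H$, $\Gamma$ and $\gamma$ be as in Proposition \ref{prop:torsion}. Apply Theorem \ref{thm:lattice} to the action of $H$ on $\Gamma$, with the norm $h$ and the vector $\gamma$. We obtain $1\neq\beta\in\Gamma$ with
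\begin{equation}\label{eqn:beta}
 h(\beta)\leq8r^4h(\al),
\end{equation}
together with a chain of subgroups of $H$. Since $\Gamma$ is a torsion-free subgroup of $L^\times$, the index in $G_f$ of the common stabilizer of elements of $\Gamma$ is the degree of the field that they generate. Linear independence in $\Gamma$ is multiplicative independence.

Put $\lambda=\log16r$ and $k=\lfloor\lambda^{1/2}(\log\lambda)^{-1/4}\rfloor$, so that $1\leq k\leq\lambda^{1/2}$. We use Lemma \ref{lemma:independent} with $s=O(\lambda)$ and $Q=e^{O(\lambda)}$, and we recall that $[G_f:H]=e^{O(\lambda)}$.

In the first case $\beta$ has degree $e^{O(\lambda)}$. Then \eqref{eqn:AV} for a single number gives $h(\beta)\geq e^{-O(\lambda)}$.

In the second case, $k$ multiplicatively independent conjugates of $\beta$ lie in a field of degree $D$ with $\log D=O(\lambda^2)$. They all have the same height, so \eqref{eqn:AV} gives
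\begin{equation}\label{eqn:AV-conjugates}
 \log\frac1{h(\beta)}\leq\frac{\log D}{k}+k(k+1)^2\log\big(1050\,k^5\log3D\big).
\end{equation}
The right hand side is $O(\lambda^2/k+k^3\log\lambda)=O(\lambda^{3/2}(\log\lambda)^{1/4})$. In both cases the theorem follows from \eqref{eqn:beta}.
\end{proof}

\begin{rmk}
The exponent $3/2$ comes only from the dependence on $k$ in \eqref{eqn:AV}. If the factor multiplying $D^{-1}$ there could be replaced by $e^{-O(k^2)}(\log3D)^{-O(k)}$, the same proof with $k$ near $\lambda$ would give a power of $r$ for every Galois group. For that choice of $k$ one uses Minkowski's bound $(2m)!$ in place of $3^{m^2}$ in Lemma \ref{lemma:independent}, and in the first case of the lemma one applies the improved inequality to a basis of $U_0$ taken from the orbit.
\end{rmk}

\subsection{Special Galois groups and proof of Theorem \ref{thm:special}}
For the symmetric and alternating groups we replace Theorem \ref{thm:lattice} by an explicit construction, which loses almost nothing.

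\begin{thmSpecial}
Let $0\neq f\in\cL$ and $r=r(f)$.
\begin{enumerate}
 \item If $G_f$ is a symmetric or alternating group, then $\|f\|_1\geq c_\ep\,r^{-1-\ep}$ for every $\ep>0$, where $c_\ep>0$ depends only on $\ep$.
 \item If $G_f$ is solvable, then $\|f\|_1\geq(2r)^{-C}$ with $C$ absolute.
\end{enumerate}
\end{thmSpecial}
\begin{proof}
Write $f=f_\al$ with $\al\in K_f$. We begin with the second part, where the abelian case is again covered by \cite{ADv}. By the last assertion of Theorem \ref{thm:lattice}, the number $\beta$ in \eqref{eqn:beta} can be taken of degree $(2r)^{O(1)}$. Then \eqref{eqn:AV} for a single number gives $h(\beta)\geq(2r)^{-O(1)}$, as required.

Now let $G_f$ be symmetric or alternating of degree $n$. By Theorem \ref{thm:main} we may assume that $r$ is large. Since $r\leq n!$, we have $n\geq(\log r)^{1/2}$. We shall use the fact that a nontrivial representation of an alternating group of degree $m\geq6$ has dimension at least $m-1$. In particular $n\leq r+1$.

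The largest abelian subfield of the normal closure $L$ of $K_f$ has degree at most two, so every root of unity in $L$ has order dividing $12$. Hence the conjugates of $\al^{12}$ generate a torsion-free group $\Gamma$ of rank $r$, on which $G_f$ acts faithfully. We write $\Gamma$ additively.

Let $j\geq1$ be the largest integer for which there are disjoint $3$-cycles $\tau_1,\ldots,\tau_j$ such that $(\tau_1-1)\cdots(\tau_j-1)$ is nonzero on $\Gamma$. Applying this operator to a suitable conjugate of $\al^{12}$, we get $0\neq\beta\in\Gamma$ with
\begin{equation}\label{eqn:beta-sym}
 h(\beta)\leq12\cdot2^j\,h(\al).
\end{equation}
By maximality, $\beta$ is fixed by every $3$-cycle on the other $n-3j$ letters. It is not fixed by $\tau_1$, because $\tau_1-1$ is injective on its own image.

We first bound $j$. Put $q=\lfloor n/3\rfloor$, and extend our list to disjoint $3$-cycles $\tau_1,\ldots,\tau_q$. The group they generate has a character on $\Gamma\otimes\bC$ which is nontrivial on $\tau_1,\ldots,\tau_j$. By maximality this character is trivial on the remaining $\tau_i$. Its orbit under the normalizer of that group in the symmetric group has $2^j\binom qj$ elements, and at least half of them are reached by even permutations. Thus
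\[
 r\geq2^{j-1}\binom qj.
\]
It follows that $j=O(\log r)$ and $j\log(q/j)\leq\log r$. Moreover $2^jn=O(r)$ if $j<q$, while $n=O(\log r)$ if $j=q$. Hence
\begin{equation}\label{eqn:j-bounds}
 j\log n=O(\log r\log\log r)\quad\text{and}\quad2^jn=O(r\log r).
\end{equation}

Let $k=\lfloor(\log r)^{1/4}\rfloor$. Choose a set $J$ of $\min\{n,3j+k\}$ letters containing those moved by $\tau_1,\ldots,\tau_j$. Then $|J|\geq\max\{k+1,6\}$. The group $\Alt(J)$ does not fix $\beta$, so the orbit $\Alt(J)\beta$ contains $k$ independent elements. All of them are fixed by the alternating group on the letters outside $J$. They therefore lie in a field of degree $D\leq2n^{3j+k}$. By \eqref{eqn:AV-conjugates} and \eqref{eqn:j-bounds},
\[
 \log\frac1{h(\beta)}\leq\log n+O\big((\log r)^{3/4}\log\log r\big).
\]
Together with \eqref{eqn:beta-sym} and \eqref{eqn:j-bounds}, this gives
\[
 h(\al)\geq r^{-1}\exp\big(-O((\log r)^{3/4}\log\log r)\big),
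\]
which is stronger than the assertion.
\end{proof}

\subsection{Products of roots and examples}
Lehmer irreducibility can be traded for a bound on the number of roots of unity.

\begin{cor}\label{cor:roots}
Let $P\in\bQ[x]$ have degree $n$, with $P(0)\neq0$, and let $w$ be the number of roots of unity in its splitting field. If $\gamma$ is a product of integer powers of roots of $P$, then either $\gamma$ is a root of unity or
\[
 h(\gamma)\geq\frac{\Phi(n)}{2w}.
\]
\end{cor}
\begin{proof}
If a quotient $\sigma\gamma^w/\gamma^w$ is a root of unity, then $\sigma\gamma/\gamma$ is a root of unity of the splitting field, and so $\sigma\gamma^w=\gamma^w$. Thus $wf_\gamma\in\cL$. Since $r(f_\gamma)\leq n$ and $\Phi$ is decreasing, Theorem \ref{thm:main} applies.
\end{proof}

\begin{example}
The factor $w$ cannot be removed. Let $P=\prod_{p\leq y}(x^p-2)$, where $p$ runs over primes, and let $N=\prod_{p\leq y}p$. Then $2^{1/N}$ is a product of integer powers of the real roots of $P$. Its height is $(\log2)/N=\exp(-(1+o(1))\sqrt{n\log n})$, where $n=\deg P$. This is far below $\Phi(n)$.
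\end{example}

\begin{example}\label{ex:sharp}
Let $\al$ be a root of $x^n-x-1$, which is irreducible with Galois group $S_n$ \cite{Osada}. Then $\al$ is a unit and is not a root of unity. The conjugates of $f=f_\al$ sum to zero, so they span the standard representation of $S_n$. In particular they are distinct. Hence $f\in\cL$ and $r(f)=n-1$. The Mahler measure of a polynomial is at most the sum of the absolute values of its coefficients, so
\[
 \|f\|_1\leq\frac{2\log3}{r(f)+1}.
\]
Thus the exponent in the first part of Theorem \ref{thm:special} is optimal, and Conjecture \ref{conj:rank} would be best possible.
\end{example}

\begin{thebibliography}{99}

\bibitem{AV} D. Allcock and J. D. Vaaler, \emph{A Banach space determined by the Weil height}, Acta Arith. \textbf{136} (2009), 279--298.

\bibitem{Am} F. Amoroso, \emph{Mahler measure on Galois extensions}, Int. J. Number Theory \textbf{14} (2018), 1605--1617.

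\bibitem{ADa} F. Amoroso and S. David, \emph{Le probl\`eme de Lehmer en dimension sup\'erieure}, J. Reine Angew. Math. \textbf{513} (1999), 145--179.

\bibitem{ADv} F. Amoroso and R. Dvornicich, \emph{A lower bound for the height in abelian extensions}, J. Number Theory \textbf{80} (2000), 260--272.

\bibitem{AM} F. Amoroso and D. Masser, \emph{Lower bounds for the height in Galois extensions}, Bull. Lond. Math. Soc. \textbf{48} (2016), 1008--1012.

\bibitem{AVi} F. Amoroso and E. Viada, \emph{Small points on rational subvarieties of tori}, Comment. Math. Helv. \textbf{87} (2012), 355--383.

\bibitem{BDEPS} N. Berry, A. Dubickas, N. D. Elkies, B. Poonen and C. Smyth, \emph{The conjugate dimension of algebraic numbers}, Q. J. Math. \textbf{55} (2004), 237--252.

\bibitem{Collins} M. J. Collins, \emph{On Jordan's theorem for complex linear groups}, J. Group Theory \textbf{10} (2007), 411--423.

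\bibitem{Dim} V. Dimitrov, \emph{A proof of the Schinzel--Zassenhaus conjecture on polynomials}, arXiv:1912.12545.

\bibitem{Dob} E. Dobrowolski, \emph{On a question of Lehmer and the number of irreducible factors of a polynomial}, Acta Arith. \textbf{34} (1979), 391--401.

\bibitem{FM} P. Fili and Z. Miner, \emph{Orthogonal decomposition of the space of algebraic numbers and Lehmer's problem}, arXiv:0911.1975.

\bibitem{BRD} \emph{Heights in algebraic extensions of bounded root discriminant}, preprint, arXiv:2612.33963.

\bibitem{J1} J. Jenvrin, \emph{Explicit lower bounds for the height in Galois extensions of number fields}, J. Th\'eor. Nombres Bordeaux \textbf{37} (2025), 469--477.

\bibitem{J2} J. Jenvrin, \emph{On the height of some generators of Galois extensions with big Galois group}, arXiv:2403.00500.

\bibitem{KL} P. Kleidman and M. Liebeck, \emph{The subgroup structure of the finite classical groups}, London Math. Soc. Lecture Note Ser. 129, Cambridge Univ. Press, 1990.

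\bibitem{LS} V. Landazuri and G. M. Seitz, \emph{On the minimal degrees of projective representations of the finite Chevalley groups}, J. Algebra \textbf{32} (1974), 418--443.

\bibitem{Lehmer} D. H. Lehmer, \emph{Factorization of certain cyclotomic functions}, Ann. of Math. \textbf{34} (1933), 461--479.

\bibitem{MW} O. Manz and T. R. Wolf, \emph{Representations of solvable groups}, London Math. Soc. Lecture Note Ser. 185, Cambridge Univ. Press, 1993.

\bibitem{Osada} H. Osada, \emph{The Galois groups of the polynomials $X^n+aX^l+b$}, J. Number Theory \textbf{25} (1987), 230--238.

\bibitem{Rov} F. Rovera, \emph{An explicit relative lower bound for the height}, arXiv:2612.08848.

\bibitem{Serre} J.-P. Serre, \emph{Algebraic groups and class fields}, Grad. Texts in Math. 117, Springer, 1988.

\end{thebibliography}

\end{document}
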